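\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}{\mathbb{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sN}{\mathsf{N}}

\begin{document}
\title{How many measurements does stable sparse recovery need?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Imaging, data streams and many other applications lead to the same question: how many linear measurements $y=Ax_o$ of an arbitrary vector $x_o\in\R^N$ are needed to compute, with high probability over the matrix $A$, an estimate $\hat x$ that satisfies
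\[
\|\hat x-x_o\|_2\le C\min_{\|u\|_0\le k}\|x_o-u\|_2\,?
\]
For fixed $C>1$ the answer has long been known to be of order $k\log(N/k)$. Two questions have remained open: (i) what is the leading constant? (ii) can an efficient decoder work with as few measurements as an unrestricted one?

This paper answers both questions when $k\to\infty$ and $N/k\to\infty$. Let $\rho_*$ be the positive solution of $(e^{\rho_*}-1)/\rho_*=C^2$. We prove that the threshold for recovery with probability tending to one is
\[
n_*=\frac{k}{1-\exp\big(-\frac{\rho_*}{2\log(N/k)}\big)}.
\]
For fixed $C$ this is $(2/\rho_*+o(1))\,k\log(N/k)$. The formula remains valid for growing $C$, under a mild lower bound on $k$. Our converse applies to every matrix and every decoder. The matching scheme runs in polynomial time and uses no information about the signal: it multiplies the columns of a Gaussian matrix by random gains and then iterates hard thresholding. The distribution of the gains is chosen so that no signal can create a harmful fixed point in the state evolution. For every $C>\sqrt{e-1}\approx1.31$, the scheme needs fewer measurements than $\ell_1$-minimization needs for exactly sparse signals.
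\end{abstract}

\begin{IEEEkeywords}
Compressed sensing, $\ell_2/\ell_2$ sparse recovery, instance optimality, hard thresholding, state evolution, power allocation, entropy power inequality.
\end{IEEEkeywords}

\section{Introduction}\label{sec:intro}
\subsection{Problem statement}

Signals met in practice are only approximately sparse, so a compressed sensing method has to be stable: its error should be comparable to that of the best sparse approximation \cite{CRT,CDD}. For $x_o\in\R^N$ let $\sigma_k(x_o)\triangleq\min_{\|u\|_0\le k}\|x_o-u\|_2$. The standard form of this requirement is
\begin{equation}\label{eq:goal}
\|\hat x-x_o\|_2\le C\,\sigma_k(x_o).
\end{equation}
For fixed $C$, a single matrix that guarantees \eqref{eq:goal} for all $x_o$ must have $\Omega(N)$ rows \cite{CDD}. Hence the matrix is drawn at random.

\begin{definition}
A \emph{scheme with $n$ measurements} is a random pair, drawn independently of $x_o$, that consists of a matrix $A\in\R^{n\times N}$ and a measurable decoder mapping $Ax_o$ to $\hat x\in\R^N$. Its \emph{failure probability} is the supremum over $x_o\in\R^N$ of the probability that \eqref{eq:goal} is violated.
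\end{definition}

This problem is known as $\ell_2/\ell_2$ sparse recovery, or as instance optimality in probability. Throughout the paper, logarithms are natural and
\[
L\triangleq\log(N/k).
\]
We would like to find the smallest $n$, up to a factor $1+o(1)$, for which the failure probability can tend to zero. Informally, our findings are the following:
\begin{itemize}
\item[(i)] There is an explicit threshold $n_*$, stated in the abstract, below which no scheme is reliable. For instance, $C=2$ requires about $0.856\,kL$ measurements.
\item[(ii)] Just above $n_*$, a polynomial-time decoder with $k$-sparse output is reliable. Hence there is no first-order computational gap when the matrix can be designed.
\item[(iii)] One formula describes the whole passage from order $kL$ measurements down to $k$ measurements as $C$ grows.
\end{itemize}

Several lines of work bear on this question, and we now compare them with ours. The first concerns the order of $n$. For constant $C$, order $kL$ measurements suffice \cite{CDD}, and $\ell_1$- or $\ell_p$-minimization can serve as the decoder \cite{Woj,SY}. For $C=1+\epsilon$, the bound $O(kL/\epsilon)$ is attained with sublinear decoding time \cite{GLPS,NS}, and it is optimal \cite{DIPW,PW11}. For large $C$, Price and Woodruff \cite{PW12} proved the lower bound $\Omega(kL/\log C)$, together with an upper bound that is larger by a factor $\log^*k$. These are the closest results to ours, and none of them determines a leading constant. As in \cite{PW11,PW12}, our converse tests the scheme on sparse vectors plus Gaussian noise. Those papers bound the information by the capacity of a Gaussian channel at one noise level. We need to use a whole range of noise levels at once.

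A second line of work obtains exact thresholds in more restricted settings. With Gaussian matrices, $\ell_1$-minimization recovers exactly sparse signals from about $2kL$ measurements and not from fewer \cite{DT,ALMT}. The information-theoretic threshold for binary signals and iid Gaussian matrices was found in \cite{RXZ}. When $k$ is proportional to $N$, the threshold is the information dimension of the signal \cite{WV}, and spatial coupling attains it efficiently \cite{KMSSZ,DJM}. There the decoder is given the empirical distribution of $x_o$, and the stability constant depends on that distribution.

A third line of work shapes the power of the signal. Sparse superposition codes reach the capacity of the Gaussian channel when the non-zero coefficients decay exponentially \cite{JB,RGV}. Fletcher, Rangan and Goyal \cite{FRG} showed that a similar profile brings a greedy support detector within a constant factor of maximum likelihood. Random rescaling of coordinates is also a familiar tool for data streams \cite{AKO}. We borrow the idea of unequal powers from these works. In \cite{JB,RGV,FRG} the designer chooses the amplitudes. In our problem an adversary chooses them, along with the tail of $x_o$, and one distribution of gains has to work against all choices.

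To the best of our knowledge, the leading constant for \eqref{eq:goal} was not previously known for any $C$, with or without a constraint on computation.

\subsection{Non-convex thresholding and state evolution}\label{sec:heuristic}

Our starting point is the analysis of approximate message passing (AMP) \cite{DMM} with non-convex thresholding functions by Zheng, Maleki, Weng, Wang and Long \cite{ZMWWL}. They let the threshold follow the current noise level, and they use scale invariance to express the fixed points of the state evolution through the risk of a scalar denoiser. Two opposite facts emerge. A coefficient far above the threshold is estimated almost without bias, so exact recovery is a stable fixed point as soon as the number of measurements exceeds the sparsity \cite[Thm.~4]{ZMWWL}. However, a coefficient near the threshold has a large risk, and a least favorable signal uses this to create a second fixed point that traps the algorithm \cite[Thm.~3]{ZMWWL}.

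The following calculation is only a motivation; its rigorous form is Proposition \ref{prop:se}. Suppose that $z\in\R^N$ is measured with $m$ Gaussian rows, and that the algorithm currently sees $z$ in Gaussian noise of variance $\tau^2$. Apply hard thresholding at $\theta=\sqrt{2L}\,\tau$, and define
\begin{equation}\label{eq:EK}
\cE(\theta)\triangleq\sum_j z_j^2\,\ind(|z_j|\le\theta),\qquad
\cK(\theta)\triangleq\sum_j\ind(|z_j|>\theta).
\end{equation}
For large $L$, the next noise variance is about $(\cE(\theta)+\tau^2\cK(\theta))/m$. Hence the algorithm makes progress as long as
\begin{equation}\label{eq:progress}
2L\,\cE(\theta)+\theta^2\cK(\theta)<m\theta^2 .
\end{equation}
In other words, a coefficient above the threshold costs one measurement, while a coefficient just below it costs $2L$. A signal with $k$ equal coefficients costs $2kL$.

Now let $z_j=D_jx_{o,j}$, where the gains $D_j$ are random. The adversary can no longer place all coefficients just below the same threshold. The worst-case scalar risk of \cite{ZMWWL} is replaced by the worst case of its average over the gain, and we are free to choose the distribution of the gain so that this average is nearly flat. It turns out that the resulting scheme is optimal among all schemes.

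\subsection{Summary and organization of the paper}

Section \ref{sec:scheme} describes the matrix and the decoder, and states the two propositions on which their analysis rests. Section \ref{sec:main} presents our main theorems. Section \ref{sec:relation} relates them to $\ell_1$-minimization and to channel coding. Section \ref{sec:proof} contains the proofs, and Section \ref{sec:conclusion} lists the questions that we leave open.

\section{Hard thresholding with optimal gains}\label{sec:scheme}
\subsection{Roadmap}

We first fix the asymptotic setting and define the matrix. We then introduce the decoder and show that it runs until \eqref{eq:progress} nearly fails. Finally, we show that the gains prevent this from happening too early.

\subsection{The measurement matrix}\label{sec:matrix}

\begin{definition}
A sequence of triples $(N,k,C)$ is called \emph{regular} if $k\to\infty$, $N/k\to\infty$ and $\liminf C>1$.
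\end{definition}

All limits are taken along such a sequence. The constants hidden in $O(\cdot)$ and $o(\cdot)$ may depend on the sequence and on parameters that we declare fixed, but never on the signal. We write $[i]=\{1,\dots,i\}$ and $\|\cdot\|=\|\cdot\|_2$. Define $\rho_*>0$ and $n_*$ by
\begin{equation}\label{eq:nstar}
\frac{e^{\rho_*}-1}{\rho_*}=\int_0^1e^{\rho_*u}du=C^2,\qquad n_*\triangleq\frac{k}{1-e^{-\rho_*/(2L)}} .
\end{equation}
The integral form gives $2\log C\le\rho_*\le4\log C$. We will also use the elementary bounds
\begin{equation}\label{eq:elem}
\max\{1,1/u\}\le\frac1{1-e^{-u}}\le1+1/u\qquad(u>0).
\end{equation}

Fix $\epsilon\in(0,1/10)$ and set
\[
\rho\triangleq\min\{(1-\epsilon)\rho_*,\,2L/\epsilon\},\qquad a\triangleq\frac1{2L},\qquad n_0\triangleq\frac{k}{1-e^{-a\rho}} .
\]
There is a constant $c>0$ such that $\rho\ge c$ for large $N$. Fix $\eta\in(0,\epsilon/100)$ so small that
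\begin{equation}\label{eq:eta}
\frac{1+\eta}{1-\eta}\Big[(1+5\eta)e^{-\epsilon c/8}+4\eta\Big]<1 .
\end{equation}
Let $Y$ have density $ae^{ay}/(e^{a\rho}-1)$ on $[0,\rho]$, and define the \emph{gain}
\begin{equation}\label{eq:gain}
D\triangleq\big(e^Y-1+\eta\big)^{1/2}.
\end{equation}
Note that $D^2\ge\eta e^Y\ge\eta$. Let $D_1,\dots,D_N$ be independent copies of $D$, and put $m\triangleq\lceil(1+20\eta)n_0\rceil$. Our matrix is
\begin{equation}\label{eq:matrix}
A\triangleq\begin{pmatrix}G\,\mathrm{diag}(D_1,\dots,D_N)\\ G'\end{pmatrix},
\end{equation}
where $G$ has $m$ rows, $G'$ has $\lceil\eta m\rceil$ rows, and the entries of both are iid $N(0,1)$ and independent of the gains. Thus the decoder receives $y=Gz$, where $z_j\triangleq D_jx_{o,j}$, and $y'=G'x_o$.

\subsection{The decoder}\label{sec:decoder}

For $S\subset[N]$ with $|S|<m$, let $\beta(S)$ minimize $\|y-G\beta\|$ among the vectors supported on $S$. Define
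\begin{equation}\label{eq:v}
r(S)\triangleq y-G\beta(S),\qquad
v(S)\triangleq\beta(S)+\frac{G^Tr(S)}{m-|S|},\qquad
\theta(S)\triangleq(1+\eta)\sqrt{2L}\,\frac{\|r(S)\|}{m-|S|}.
\end{equation}
Start from $S_0=\emptyset$. For $t=0,1,\dots,t_{\max}\triangleq\lceil3\eta^{-1}m\log N\rceil$, and as long as $|S_t|<m$, compute
\begin{equation}\label{eq:iter}
S_{t+1}=\{j:|v_j(S_t)|>\theta(S_t)\},\qquad \hat z^t_j=v_j(S_t)\,\ind(j\in S_{t+1}).
\end{equation}
Let $\hat x^t$ be obtained from $(\hat z^t_j/D_j)_{j\le N}$ by keeping the $k$ entries of largest magnitude. The output $\hat x$ is the candidate $\hat x^t$ that minimizes $\|y'-G'\hat x^t\|$. The decoder uses $O(t_{\max}(mN+m^3))$ operations on real numbers.

Iteration \eqref{eq:iter} is a form of hard thresholding pursuit \cite{Fou}, with a threshold that follows the noise level as in \cite{StOMP,ZMWWL}. The least squares step plays the role of the Onsager correction of AMP. The last step is cross validation \cite{Ward}.

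\subsection{Fixed points of state evolution}

State evolution theorems for AMP usually concern $m$ proportional to $N$ and a bounded number of iterations. Here $m=o(N)$, the dynamic range of $z$ is arbitrary, and $m$ may be far too small for $G$ to have the restricted isometry property of order $k$. Our first proposition shows that \eqref{eq:progress} nevertheless governs the algorithm.

\begin{proposition}\label{prop:se}
Suppose that $L\to\infty$, $k\le m=O(kL)$ and $m/L\to\infty$. Let $z\in\R^N$ and $\Gamma\subset[N]$ with $|\Gamma|=k$ be deterministic. With probability $1-o(1)$ there is an iteration $t\le t_{\max}$ at which either $\hat z^t=z$, or the following hold for some $\vartheta>0$ and some $B\subset[N]$:
\begin{itemize}
\item[(i)] $2L\,\cE(\vartheta)+\vartheta^2\cK(\vartheta)>(1-8\eta)m\vartheta^2$.
\item[(ii)] Let $j\notin B$. If $j\in S_{t+1}$, then $|\hat z^t_j-z_j|\le2\eta|z_j|$. If $j\notin S_{t+1}$, then $|z_j|\le\vartheta$.
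\item[(iii)] $\sum_{j\in B\cup(\Gamma\cap S_{t+1})}(\hat z^t_j-z_j)^2\le(O(k)+o(m))\,\vartheta^2/L$.
\end{itemize}
\end{proposition}

The proof is given in Section \ref{sec:proofse}. Part (i) says that the algorithm reaches an approximate fixed point. Parts (ii) and (iii) say that its error there comes essentially from the coefficients below $\vartheta$.

\subsection{Optimal gains}

The distribution \eqref{eq:gain} is designed to satisfy the following inequality.

\begin{lemma}\label{lem:equalizer}
For every $u\in\R$ and $\theta>0$,
\[
\E\Big[2L\,(D^2+1-\eta)\,u^2\,\ind(D|u|\le\theta)+\theta^2\,\ind(D|u|>\theta)\Big]\le\frac{n_0}{k}\,\theta^2 .
\]
\end{lemma}

The left side has two parts. The first is the contribution of a coefficient $u$ to \eqref{eq:progress}. The second, with weight $2L(1-\eta)$, is the error $u^2$ that we incur if the coefficient is missed. Their sum has the same bound at every amplitude, so the adversary gains nothing by mixing amplitudes.

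From now on, $\Gamma$ denotes the positions of the $k$ largest entries of $|x_o|$, and
\[
\cM(\theta)\triangleq\sum_{j\in\Gamma}x_{o,j}^2\,\ind(|z_j|\le\theta).
\]

\begin{proposition}\label{prop:gain}
Consider a regular sequence that satisfies
\begin{equation}\label{eq:kcond}
\frac{k}{\min\{L,\log C\}^2}\to\infty .
\end{equation}
With probability $1-o(1)$ over the gains, simultaneously for all $\theta>0$,
\begin{equation}\label{eq:W}
2L\,\cE(\theta)+\theta^2\cK(\theta)+2L(1-\eta)\cM(\theta)\le(1+3\eta)\big(n_0\theta^2+2L\,\E(D^2)\,\sigma_k(x_o)^2\big).
\end{equation}
\end{proposition}

Lemma \ref{lem:equalizer} and Proposition \ref{prop:gain} are proved in Section \ref{sec:proofgain}. Since $m$ is slightly larger than $n_0$, inequality \eqref{eq:W} forces $\cM(\vartheta)$ to be at most about $\E(D^2)\sigma_k(x_o)^2$ at \emph{every} approximate fixed point $\vartheta$. The squared approximation factor is therefore about $1+\E(D^2)\approx\E(e^Y)$, which is the origin of the equation for $\rho_*$.

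\section{Our contributions}\label{sec:main}

Our first theorem describes the performance of the scheme.

\begin{theorem}\label{thm:upper}
Consider a regular sequence that satisfies \eqref{eq:kcond}, and fix $\epsilon\in(0,1/10)$. For large $N$, the scheme of Section \ref{sec:scheme} uses at most $(1+2\epsilon)n_*$ measurements. It runs in polynomial time, its output is $k$-sparse, and its failure probability tends to zero.
\end{theorem}

The proof is presented in Section \ref{sec:proofupper}. Condition \eqref{eq:kcond} always holds when $C$ is bounded. It holds for every $C$ when $k/\log^2N\to\infty$. Our second theorem shows that no other matrix or decoder does better.

\begin{theorem}\label{thm:lower}
Along a regular sequence, consider any schemes with $n$ measurements whose failure probability tends to zero. Then $\liminf n/n_*\ge1$.
\end{theorem}

This theorem is proved in Section \ref{sec:prooflower}. It places no restriction on the running time or on the sparsity of the output. Since $\rho_*/(2\log C)\to1$ as $C\to\infty$, the two theorems have the following consequence.

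\begin{corollary}\label{cor:regimes}
Along a regular sequence that satisfies \eqref{eq:kcond}, the threshold for vanishing failure probability is, up to a factor $1+o(1)$,
\begin{itemize}
\item[(i)] $\dfrac{2}{\rho_*}\,k\log(N/k)$, if $C$ is fixed;
\item[(ii)] $\dfrac{k\log(N/k)}{\log C}$, if $C\to\infty$ and $\log C=o(\log(N/k))$;
\item[(iii)] $\dfrac{k}{1-e^{-\gamma}}$, if $C=(N/k)^\gamma$ for a fixed $\gamma>0$.
\end{itemize}
In each case the threshold is the same for polynomial-time decoders and for unrestricted ones.
\end{corollary}

\begin{remark}
For $C=1.1$, $2$ and $10$, the constant $2/\rho_*$ is approximately $5.41$, $0.856$ and $0.309$. As $C\downarrow1$ it behaves like $1/(2(C-1))$.
\end{remark}

\begin{remark}
By \eqref{eq:elem}, $n_*$ is of order $k+kL/\log C$. Hence, under \eqref{eq:kcond}, the factor $\log^*k$ in the upper bound of \cite{PW12} is unnecessary.
\end{remark}

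\section{Relation with $\ell_1$-minimization and channel coding}\label{sec:relation}

A scheme that satisfies \eqref{eq:goal} recovers $k$-sparse vectors exactly. Therefore $\ell_1$-minimization with a Gaussian matrix needs about $2kL$ measurements however large $C$ is \cite{DT,ALMT}. Our threshold is smaller as soon as $\rho_*>1$, that is, $C>\sqrt{e-1}$.

The capacity of the Gaussian channel suggests a different guess. The support carries $kL$ nats, and a measurement at signal-to-noise ratio $C^2-1$ carries $\log C$ nats, so one may expect the threshold $kL/\log C$. Corollary \ref{cor:regimes} confirms this guess only in case (ii). In case (i) fewer measurements suffice, because the decoder may miss a fraction of the coefficients, and this fraction may depend on their size. The matrix then acts as a broadcast code whose layers are decoded at different noise levels \cite{SS}, and we adapt Bergmans' converse \cite{Ber} to it. In case (iii) more measurements are needed, because each coefficient that has been located still has an unknown value, which occupies one dimension from then on. These two effects lead to the two parts of the proof of Theorem \ref{thm:lower}.

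\section{Proofs of the main results}\label{sec:proof}

\subsection{Standard facts}

We use the following published results \cite{DS,Led,CT,Ber}. Here $u>0$, and $\sH$ and $\sh$ denote entropy and differential entropy.
\begin{itemize}
\item[(F1)] If a $p\times q$ matrix with $q\le p$ has iid $N(0,1)$ entries, then with probability at least $1-2e^{-u}$ all its singular values are within $\sqrt q+\sqrt{2u}$ of $\sqrt p$.
\item[(F2)] A centered Gaussian vector in $\R^q$ with covariance at most $I$ has norm at most $\sqrt q+\sqrt{2u}$ with probability at least $1-e^{-u}$.
\item[(F3)] For every $\alpha\in(0,1)$ there is a number $\varrho(\alpha)$, independent of the dimension, with the following property. If a set has standard Gaussian measure at least $\alpha$, then its $\varrho(\alpha)$-neighborhood has measure at least $1-\alpha$.
\item[(F4)] For $X\in\R^n$ with a density and finite second moment, and for $W$ with finitely many values, let $\sN(X|W)\triangleq e^{2\sh(X|W)/n}/(2\pi e)$. If $Z\sim N(0,I)$ is independent of $(X,W)$, then $\sN(X+\sqrt\delta Z|W)\ge\sN(X|W)+\delta$. Also, $\sN(X)\le\mathrm{tr}(\mathrm{Cov}X)/n$.
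\end{itemize}

\subsection{Gaussianity of the effective noise}\label{sec:gauss}

In this section and the next, we work under the assumptions of Proposition \ref{prop:se}. The sets $S_t$ depend on $G$. We handle this by controlling $v(S)$ on a deterministic family of sets, and then showing that the iteration stays in this family.

Relabel the coordinates so that $|z_1|\ge|z_2|\ge\cdots$. Let $T\triangleq[2m]$, which is a subset of $[N]$ for large $N$ because $m=O(kL)=o(N)$. Set
\[
f\triangleq\lceil m/L^{3/2}\rceil,\qquad h\triangleq\lceil m/L^{3/4}\rceil .
\]
Since $L\to\infty$ and $m/L\to\infty$, we have
\begin{equation}\label{eq:scales}
m/L=o(h),\qquad f=o(h),\qquad h\log(2em/h)+\log m=o(fL),\qquad fL=o(m).
\end{equation}
For the third relation, note that $fL\ge\max\{L,m/\sqrt L\}\ge m^{2/3}$. Define
\begin{align*}
\cR&\triangleq\{R\subset T:\ |R\,\triangle\,[i]|\le h\text{ for some }0\le i\le2m\},\\
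\cF&\triangleq\{F\subset T^c:\ |F|\le f\},\qquad \cA\triangleq\{R\cup F:\ R\in\cR,\ F\in\cF\}.
\end{align*}
From \eqref{eq:scales} and $f\ge k/L^{3/2}$ we obtain
\begin{equation}\label{eq:count}
|\cR|\le(2m+1)(2em/h)^h=e^{o(fL)},\qquad|\cF|\le(eN/f)^f\le e^{(1+o(1))fL}.
\end{equation}
We call $S$ \emph{admissible} if $S\in\cA$ and $|S|\le(1-\eta)m$. For such $S$ define
\[
\tau(S)^2\triangleq\frac{\|z_{S^c}\|^2}{m-|S|},\qquad\xi(S)\triangleq v(S)-z .
\]
Since $T\setminus S$ has at least $m$ elements,
\begin{equation}\label{eq:small}
|z_j|\le\tau(S)\quad\text{for all }j\notin T .
\end{equation}

\begin{lemma}\label{lem:gauss}
With probability $1-o(1)$, the following hold uniformly over all admissible $S$ with $\tau(S)>0$:
\begin{itemize}
\item[(a)] $\theta(S)=(1+\eta+o(1))\sqrt{2L}\,\tau(S)$.
\item[(b)] $\|\xi_U(S)\|^2\le O(|U|+fL)\,\tau(S)^2$ for all $U\in\cA\cup\{\Gamma\}$.
\item[(c)] $\|v_U(S)\|^2\le(2+o(1))fL\,\tau(S)^2$ for all $U\in\cF$.
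\end{itemize}
\end{lemma}

\begin{proof}
Fix $S$ and write $d=m-|S|\ge\eta m$, $\tau=\tau(S)$ and $w=z_{S^c}/\|z_{S^c}\|$. The vector $g=G_{S^c}w$ is standard Gaussian, and $G_S$, $g$ and $G_{S^c}(I-ww^T)$ are independent. Let $P$ be the projection onto the orthogonal complement of the columns of $G_S$. Then $r(S)=\|z_{S^c}\|Pg$, and $\chi\triangleq\|Pg\|^2$ is chi-squared with $d$ degrees of freedom. Substituting $G_{S^c}=gw^T+G_{S^c}(I-ww^T)$ in \eqref{eq:v} gives
\begin{equation}\label{eq:law}
\frac{\|r(S)\|}{d}=\tau\sqrt{\frac\chi d},\qquad
v_{S^c}(S)=\frac\chi d\,z_{S^c}+\tau\sqrt{\frac\chi d}\,Z,\qquad
\xi_S(S)=\|z_{S^c}\|\,(G_S^TG_S)^{-1}G_S^Tg,
\end{equation}
where $Z\sim N(0,I-ww^T)$.

Apply (F1) and (F2) with $u=3fL$. By \eqref{eq:count}, we can take a union bound over all pairs $(S,U)$ in (b). First we obtain $\chi/d=1+O(\sqrt{fL/m})$. This proves (a), and it gives $(\chi/d-1)^2\|z_{S^c}\|^2=O(fL)\tau^2$. Next, $\|Z_{U\setminus S}\|^2=O(|U|+fL)$. Finally, the smallest singular value of $G_S$ is at least $\eta\sqrt m/3$. Given such a $G_S$, the vector $\xi_S(S)$ is centered Gaussian with covariance at most $O(\tau^2)I$, so $\|\xi_{U\cap S}(S)\|^2=O(|U|+fL)\tau^2$. This proves (b).

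Part (c) needs the exact constant $2$, which a union bound over all pairs $(S,U)$ would not give. We first consider only admissible sets $R\in\cR$. Apply (F2) with $u=\log(|\cR||\cF|)+\sqrt{fL}\le(1+o(1))fL$. By \eqref{eq:small}, $\|z_U\|\le\sqrt f\,\tau(R)$ for $U\in\cF$. Hence \eqref{eq:law} shows that, with probability $1-o(1)$,
\begin{equation}\label{eq:cR}
\|v_U(R)\|\le(1+o(1))\sqrt{2fL}\,\tau(R)\quad\text{for all admissible }R\in\cR\text{ and all }U\in\cF .
\end{equation}

Now let $S=R\cup F$ be admissible, let $U\in\cF$, and put $V=F\cup U$ and $d_0=m-|R|=d+|F|$. Let $P_0$ be the projection onto the orthogonal complement of the columns of $G_R$, and let $M=G_V^TP_0G_V/d_0$. Given $G_R$, the matrix $d_0M$ is the Gram matrix of a $d_0\times|V|$ standard Gaussian matrix. By (F1) with $u=3fL$, we have $\|M-I\|_{\rm op}=o(1)$ simultaneously for all triples $(R,F,U)$, with probability $1-o(1)$.

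Write $\beta=\beta(S)$. Since $r(S)=P_0r(S)=r(R)-P_0G_V\beta_V$, we have
\[
G_V^Tr(S)=d_0\big(v_V(R)-M\beta_V\big).
\]
The left side vanishes on $F$, and $\beta_V$ is supported on $F$. Hence $M_{FF}\beta_F=v_F(R)$, and $\|\beta_V\|\le(1+o(1))\|v_F(R)\|$. Moreover,
\[
v_V(S)=\frac{d_0}{d}\,v_V(R)+\Big(I-\frac{d_0}{d}M\Big)\beta_V .
\]
As $d_0/d=1+o(1)$, this gives $\|v_U(S)\|\le(1+o(1))\|v_U(R)\|+o(1)\|v_F(R)\|$. Finally, \eqref{eq:small} implies
\[
d_0\tau(R)^2=d\,\tau(S)^2+\|z_F\|^2\le d_0\tau(S)^2 .
\]
Combining the last two bounds with \eqref{eq:cR} proves (c).
\end{proof}

\subsection{Proof of Proposition \ref{prop:se}}\label{sec:proofse}

We work on the event of Lemma \ref{lem:gauss}, and we assume that any $m$ columns of $G$ are linearly independent, which holds almost surely. Suppose that $S=S_t$ is admissible. If $\tau(S)=0$, then $\beta(S)=z$ and $r(S)=0$, so $\hat z^t=z$. Assume therefore that $\tau=\tau(S)>0$, and write
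\[
\theta=\theta(S),\qquad\vartheta=(1+\eta)\theta,\qquad\xi=\xi(S),\qquad S'=S_{t+1},\qquad\hat z=\hat z^t .
\]

\emph{Step 1: (ii) and (iii) hold.} If $S'\setminus T$ contained a set $U$ of size $f$, then Lemma \ref{lem:gauss}(a) would give $\|v_U(S)\|^2>f\theta^2\ge2(1+\eta)fL\tau^2$. This contradicts Lemma \ref{lem:gauss}(c). Hence $S'\setminus T\in\cF$.

Let $B_0=\{j\in T:|\xi_j|>\eta\theta\}$. Every $U\subset B_0$ with $|U|\le h$ belongs to $\cA$. Lemma \ref{lem:gauss}(b) and $h=o(fL)$ give $|U|\eta^2\theta^2=O(fL)\tau^2$, that is, $|U|=O(f)$. Since $f=o(h)$, we conclude that $|B_0|=O(f)$. Thus $B\triangleq B_0\cup(S'\setminus T)$ belongs to $\cA$, and $\|\xi_B\|^2=O(fL)\tau^2$.

Let $j\notin B$. If $j\in S'$, then $j\in T$, so $|\xi_j|\le\eta\theta$ and $|z_j|\ge(1-\eta)\theta$. Hence $|\hat z_j-z_j|\le2\eta|z_j|$. If $j\in T\setminus S'$, then $|z_j|\le\theta+\eta\theta=\vartheta$. If $j\notin T$, then $|z_j|\le\tau\le\vartheta$ by \eqref{eq:small}. This proves (ii).

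For $j\in B\setminus S'$ we have $j\in B_0$, so $|z_j|\le\theta+|\xi_j|\le(1+1/\eta)|\xi_j|$. Therefore
\begin{equation}\label{eq:B}
\|(\hat z-z)_B\|^2=O(fL)\tau^2=o(m)\tau^2 .
\end{equation}
Adding the bound of Lemma \ref{lem:gauss}(b) for $U=\Gamma$, and using $\tau^2=O(\vartheta^2/L)$, we obtain (iii).

\emph{Step 2: if (i) fails, then $S'$ is admissible and $\tau(S')^2\le(1-\eta)\tau^2$.} Put $i=\cK(\vartheta)$, so that $\{j:|z_j|>\vartheta\}=[i]$. The failure of (i) implies
\begin{equation}\label{eq:notstuck}
i\le(1-8\eta)m,\qquad\cE(\vartheta)\le(1-8\eta)(m-i)\frac{\vartheta^2}{2L}.
\end{equation}
By Step 1, every element of $(S'\cap T)\,\triangle\,[i]$ either lies in $B_0$ or satisfies $(1-\eta)\theta\le|z_j|\le\vartheta$. The number of indices of the second kind is at most $\cE(\vartheta)/((1-\eta)\theta)^2=O(m/L)$. By \eqref{eq:scales}, the symmetric difference has at most $h$ elements. Hence $S'\in\cA$ and $|S'|\le i+h+f\le(1-\eta)m$, so $S'$ is admissible.

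By (ii) and \eqref{eq:B}, $\|z_{(S')^c}\|^2\le\cE(\vartheta)+o(m)\tau^2$. Also, $m-|S'|\ge(1-o(1))(m-i)$ because $m-i\ge8\eta m$. Thus \eqref{eq:notstuck} and Lemma \ref{lem:gauss}(a) give
\[
\tau(S')^2\le\big[(1-8\eta)(1+\eta)^4+o(1)\big]\tau^2\le(1-\eta)\tau^2 .
\]

\emph{Step 3: the number of iterations.} Let $S$ be admissible with $\tau(S)>0$, and let $j\le m$ be the smallest index outside $S$. Then $\tau(S)^2\in[z_j^2/m,\,Nz_j^2]$. A positive sequence that shrinks by a factor at most $1-\eta$ at every step has at most $1+\eta^{-1}\log(Nm)\le3\eta^{-1}\log N$ terms in each of these $m$ intervals. The set $S_0=\emptyset$ is admissible. Hence, by Step 2, there is a $t\le t_{\max}$ such that $S_t$ is admissible and either $\tau(S_t)=0$ or (i) holds. Step 1 completes the proof. \hfill$\Box$

\subsection{Proofs of Lemma \ref{lem:equalizer} and Proposition \ref{prop:gain}}\label{sec:proofgain}

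\subsubsection{Proof of Lemma \ref{lem:equalizer}}
We may assume that $u\ne0$. Put $t=\theta^2/u^2$. The variable $e^Y=D^2+1-\eta$ has density $as^{a-1}/(e^{a\rho}-1)$ on $[1,e^\rho]$, and $D|u|\le\theta$ means $e^Y\le t+1-\eta$. Let $q$ be the point of $[1,e^\rho]$ closest to $t+1-\eta$. Then $q-1\le t$. Since $2La=1$, the expectation in the lemma equals
\[
\frac{\theta^2}{e^{a\rho}-1}\Big[\frac1t\int_1^qs^a\,ds+e^{a\rho}-q^a\Big]
\le\frac{\theta^2e^{a\rho}}{e^{a\rho}-1}=\frac{n_0}{k}\theta^2 ,
\]
where we used $\int_1^qs^ads\le(q-1)q^a\le tq^a$. \hfill$\Box$

\subsubsection{Proof of Proposition \ref{prop:gain}}
Write the left side of \eqref{eq:W} as $W(\theta)=\sum_jW_j(\theta)$, where $W_j$ is the contribution of coordinate $j$. Put $Q\triangleq2L\,\E(D^2)\sigma_k(x_o)^2$. The terms $W_j$ are independent. Each is non-decreasing in $\theta$, since it equals $\theta^2$ for $\theta<|z_j|$ and a constant not smaller than $z_j^2$ for $\theta\ge|z_j|$.

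For $j\notin\Gamma$ we have $W_j(\theta)\le2L\min\{\theta^2,z_j^2\}$. Therefore
\begin{equation}\label{eq:tailvar}
\sum_{j\notin\Gamma}\E W_j(\theta)\le Q,\qquad\sum_{j\notin\Gamma}\mathrm{Var}\,W_j(\theta)\le2L\theta^2Q .
\end{equation}
Together with Lemma \ref{lem:equalizer}, this gives $\E W(\theta)\le n_0\theta^2+Q$.

Consider the grid $\theta_i^2=(1+\eta)^i$, $i\in\mathbb Z$. For $j\in\Gamma$, the bound $e^Y\le D^2/\eta$ lets us write
\[
\frac{W_j(\theta_i)}{\theta_i^2}=X_{ij}+\ind(|z_j|>\theta_i),\qquad
0\le X_{ij}\le\frac{2L}{\eta}\,\frac{z_j^2}{\theta_i^2}\,\ind(|z_j|\le\theta_i).
\]
Summing a geometric series gives $\sum_iX_{ij}^2=O(L^2)$ for every value of $z_j$. Since $\eta\le D_j^2\le e^\rho$, the indicator $\ind(|z_j|>\theta_i)$ is deterministic for all but $O(1+\rho)=O(L)$ values of $i$. Hence $\sum_i\theta_i^{-4}\,\mathrm{Var}\,W_j(\theta_i)=O(L^2)$. By Chebyshev's inequality and \eqref{eq:tailvar},
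\begin{align*}
\sum_{i\in\mathbb Z}\PP\big(W(\theta_i)>(1+\eta)(n_0\theta_i^2+Q)\big)
&\le O\Big(\frac{kL^2}{n_0^2}\Big)+\frac{2L}{\eta^2n_0}\sum_{i\in\mathbb Z}\frac{n_0\theta_i^2\,Q}{(n_0\theta_i^2+Q)^2}\\
&=O\Big(\frac{kL^2}{n_0^2}+\frac L{n_0}\Big).
\end{align*}
By \eqref{eq:elem} and $\rho\le4\log C$,
\begin{equation}\label{eq:Ln0}
\frac{L}{n_0}\le\frac{2\min\{L,\log C\}}{k}.
\end{equation}
So the sum of the probabilities tends to zero under \eqref{eq:kcond}. If none of these events occurs, then for $\theta_{i-1}\le\theta\le\theta_i$ monotonicity gives $W(\theta)\le W(\theta_i)\le(1+\eta)^2(n_0\theta^2+Q)$. This implies \eqref{eq:W}. \hfill$\Box$

\subsection{Proof of Theorem \ref{thm:upper}}\label{sec:proofupper}

\emph{Step 1: the number of measurements.} If $\rho=(1-\epsilon)\rho_*$, the concavity of $1-e^{-u}$ gives $n_0\le n_*/(1-\epsilon)$. If $\rho=2L/\epsilon$, then $n_0=k/(1-e^{-1/\epsilon})\le n_*/(1-\epsilon)$ as well. Hence $A$ has at most $(1+22\eta)n_0\le(1+2\epsilon)n_*$ rows for large $N$.

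\emph{Step 2: the mean gain.} The function $\varphi(s)=\log\int_0^1e^{su}du$ is convex and $\varphi'(0)=1/2$. Since $\rho_*-\rho\ge\epsilon\rho$, we get $\varphi(\rho)\le2\log C-\epsilon\rho/2$. The density of $Y$ is at most $e^{a\rho}/\rho$, and $a\le\epsilon/4$ for large $N$. Therefore
\begin{equation}\label{eq:meangain}
1\le\E(e^Y)\le e^{a\rho+\varphi(\rho)}\le C^2e^{-\epsilon\rho/4}.
\end{equation}

\emph{Step 3: one candidate is accurate.} Write $\sigma_k=\sigma_k(x_o)$. Condition on gains for which \eqref{eq:W} holds. By \eqref{eq:elem}, \eqref{eq:Ln0} and \eqref{eq:kcond}, we have $k\le m=O(kL)$ and $m/L\to\infty$. Hence Proposition \ref{prop:se} applies. We claim that the iteration $t$ that it provides satisfies
\begin{equation}\label{eq:candidate}
\|\hat x^t-x_o\|\le\big[(1+5\eta)e^{-\epsilon c/8}+4\eta+o(1)\big]C\sigma_k .
\end{equation}
If $\hat z^t=z$, the left side equals $\sigma_k$, and \eqref{eq:candidate} follows from \eqref{eq:meangain}.

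Otherwise, combine part (i) of Proposition \ref{prop:se} with \eqref{eq:W}. Since $(1-8\eta)m\ge(1+10\eta)n_0$, we obtain
\[
7\eta\,n_0\vartheta^2+2L(1-\eta)\cM(\vartheta)\le(1+3\eta)\,2L\,\E(D^2)\sigma_k^2 .
\]
It follows that
\begin{equation}\label{eq:fixedpoint}
\cM(\vartheta)\le(1+5\eta)\E(D^2)\sigma_k^2,\qquad m\vartheta^2/L=O\big(\E(D^2)\sigma_k^2\big).
\end{equation}
Let $S'=S_{t+1}$ and $u_j=\hat z^t_j/D_j$. We have $D_j^2\ge\eta$, $k/m\le\rho/(2L)$ and $\E(D^2)\le\E(e^Y)$. Thus part (iii), \eqref{eq:fixedpoint} and \eqref{eq:meangain} give
\[
\Delta\triangleq\sum_{j\in B\cup(\Gamma\cap S')}(u_j-x_{o,j})^2
\le\big(O(\rho/L)+o(1)\big)e^{-\epsilon\rho/4}C^2\sigma_k^2=o(1)\,C^2\sigma_k^2 .
\]
Let $x'$ agree with $u$ on $S'$ and with $x_o$ elsewhere. By part (ii),
\[
\|x'-x_o\|^2\le4\eta^2\sigma_k^2+\Delta,\qquad
\|(x_o)_{(\Gamma\cap S')^c}\|^2\le\sigma_k^2+\cM(\vartheta)+\Delta .
\]
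The vector $\hat x^t$ is a best approximation of $x'$ among the $k$-sparse vectors supported on $S'$. Comparing it with the restriction of $x'$ to $\Gamma\cap S'$, we get
\[
\|\hat x^t-x_o\|\le\|x'_{(\Gamma\cap S')^c}\|+\|x'-x_o\|\le\|(x_o)_{(\Gamma\cap S')^c}\|+2\|x'-x_o\| .
\]
Finally, $1+\E(D^2)=\E(e^Y)+\eta\le(1+\eta)\E(e^Y)$. So \eqref{eq:fixedpoint} and \eqref{eq:meangain} give $\sigma_k^2+\cM(\vartheta)\le(1+5\eta)^2e^{-\epsilon c/4}C^2\sigma_k^2$. This proves \eqref{eq:candidate}.

\emph{Step 4: cross validation.} The candidates are independent of $G'$. There are $O(m^2)$ of them, because $\log N=L+\log k=O(m)$. By (F1) with $q=1$ and a union bound, with probability $1-o(1)$ every $\|G'(\hat x^t-x_o)\|$ lies within a factor $1\pm\eta$ of $\lceil\eta m\rceil^{1/2}\|\hat x^t-x_o\|$. Hence the error of $\hat x$ is at most $(1+\eta)/(1-\eta)$ times the right side of \eqref{eq:candidate}. By \eqref{eq:eta}, this is at most $C\sigma_k$ for large $N$. All the estimates are uniform in $x_o$. \hfill$\Box$

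\subsection{Proof of Theorem \ref{thm:lower}}\label{sec:prooflower}

\subsubsection{Main part}
The notation introduced in this proof is independent of that of the scheme. Suppose that $n\le(1-\epsilon)n_*$ along a subsequence, for some fixed $\epsilon\in(0,1)$. By adding rows, we may assume that $n=\lfloor(1-\epsilon)n_*\rfloor$. Note that $n=O(kL)=o(N)$. After passing to a further subsequence, either $C\to C_0\in(1,\infty)$ or $C\to\infty$. We derive a contradiction in each case.

We will test the scheme on a bounded number of signal distributions. By averaging, we can fix a realization of the matrix and the decoder that fails with probability $o(1)$ under each of them. We can also assume that $AA^T=I_n$, since we may replace $A$ by a matrix with $n$ orthonormal rows whose row space contains that of $A$.

Take $k$ disjoint blocks of $b=\lfloor N/k\rfloor$ coordinates. Let $s=(s_1,\dots,s_k)$ have independent entries, with $s_i$ uniform on block $i$. Then $\sH(s)=k\log b=(1-o(1))kL$. Our test signals are
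\[
x_o=\bar x+\frac{\omega}{\sqrt b}\,w,\qquad\bar x=\sum_{i=1}^k\gamma_ie_{s_i},\qquad w\sim N(0,I_N).
\]
Here $e_j$ is the $j$th unit vector, $\omega>0$ is a noise level, and $s$, $\gamma$, $w$ are independent. The amplitudes $\gamma_i$ are either all equal to one or iid $N(0,1)$. Observing $Ax_o$ is equivalent to observing
\[
y_\omega\triangleq\sqrt b\,A\bar x+\omega Z,\qquad Z=Aw\sim N(0,I_n).
\]
For both choices of amplitudes, $\mathrm{Cov}(\sqrt b\,A\bar x)\preceq I_n$. The next two lemmas turn the guarantee \eqref{eq:goal} into information about $s$.

\begin{lemma}\label{lem:reduction}
Suppose that $C\omega=O(1)$ and that the decoder fails with probability $o(1)$ at level $\omega$. Then its output $\hat x=\hat x(y_\omega)$ satisfies $\|\hat x-\bar x\|^2\le(C^2-1)\omega^2k+o(k)$ with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Let $\nu=\omega/\sqrt b$ and $w_\perp=(I-A^TA)w$. The vector $w_\perp$ is independent of $(\bar x,\hat x)$. Since $n=o(N)$, with probability $1-o(1)$ both $\nu^2\|w\|^2$ and $\nu^2\|w_\perp\|^2$ equal $\omega^2k+o(k)$, and $\nu^2\|w-w_\perp\|^2=o(k)$. Since $\sigma_k(x_o)\le\nu\|w\|$, the guarantee \eqref{eq:goal} then gives
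\[
\|\hat x-\bar x-\nu w_\perp\|^2\le C^2\omega^2k+o(k).
\]
In particular, $\|\hat x-\bar x\|^2=O(k)$. Given $(\bar x,\hat x)$, the cross term $\nu\langle\hat x-\bar x,w_\perp\rangle$ is centered Gaussian with variance at most $\nu^2\|\hat x-\bar x\|^2$. Hence it is $o(k)$ with probability $1-o(1)$. Expanding the square completes the proof.
\end{proof}

\begin{lemma}\label{lem:list}
Let $J\subset[k]$ be a function of $s$, and let $\Lambda\subset[N]$ be a function of $y_\omega$ that always has $O(k)$ elements. Then
\[
\sH(J,s_J\,|\,y_\omega)\le O(k)+L\,\E\big|\{i\in J:s_i\notin\Lambda\}\big| .
\]
\end{lemma}

\begin{proof}
Given $y_\omega$, the two sets $J$ and $\{s_i:i\in J\}\cap\Lambda$ take at most $2^{k+|\Lambda|}$ values. They determine $s_J$ except for the entries outside $\Lambda$, and each of those has $b\le e^L$ possible values.
\end{proof}

\subsubsection{The case $C\to C_0<\infty$}
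Here $2kL/n\to\rho_1\triangleq\rho_*(C_0)/(1-\epsilon)$. Take all $\gamma_i=1$. Fix an integer $p\ge2$ and $\eta\in(0,1/20)$, and define
\[
\delta\triangleq\frac1{p(C^2-1)},\qquad\omega_\ell^2\triangleq(p-\ell)\delta,\qquad y^{\ell}\triangleq y_{\omega_\ell}\qquad(1\le\ell\le p-1).
\]
We test the decoder at the slightly higher levels $\sqrt{1+\eta}\,\omega_\ell$.

\emph{Step 1: a fraction $\ell/p$ of the support is found at level $\ell$.} By Lemma \ref{lem:reduction}, $\|\hat x-\bar x\|^2\le((1+\eta)(1-\ell/p)+o(1))k$ with probability $1-o(1)$. Let $\Lambda(y)=\{j:|\hat x_j(y)|>\eta\}$, replaced by the empty set if it has more than $3k/\eta^2$ elements. This replacement occurs with probability $o(1)$. Each $s_i$ with $|\hat x_{s_i}|\le\eta$ contributes at least $(1-\eta)^2$ to the squared error, and $(1+\eta)/(1-\eta)^2\le1+4\eta$. Define
\[
\pi_j(y)\triangleq\PP\big(j\in\Lambda(y+\sqrt\eta\,\omega_\ell Z')\big),\qquad Z'\sim N(0,I_n).
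\]
We have shown that $\sum_i\E\,\pi_{s_i}(y^\ell)\ge(\ell/p-4\eta-o(1))k$. Hence the set
\[
J_\ell\triangleq\big\{i:\E[\pi_{s_i}(y^\ell)\,|\,s]\ge\eta\big\}
\]
satisfies $\E|J_\ell|\ge(\ell/p-5\eta-o(1))k$. The \emph{layer} $V_\ell\triangleq(J_\ell,s_{J_\ell})$ is a function of $s$ alone, and $\sH(s|V_\ell)\le(k-\E|J_\ell|)\log b$. Therefore
\begin{equation}\label{eq:HV}
\sH(V_\ell)\ge(\ell/p-5\eta-o(1))kL .
\end{equation}

\emph{Step 2: the layer $V_\ell$ is almost determined by $y^\ell$.} This is a blowing-up argument in the spirit of \cite{AGK}. Fix $s$ and $i\in J_\ell$, and let $g(\zeta)=\pi_{s_i}(\sqrt b\,A\bar x+\omega_\ell\zeta)$. Since $\E g(Z)\ge\eta$, the set $\{g\ge\eta/2\}$ has Gaussian measure at least $\eta/2$. By (F3), $Z$ is within distance $\varrho=\varrho(\eta/2)$ of this set with probability at least $1-\eta$. The Cauchy--Schwarz inequality, applied to the likelihood ratio of two shifted Gaussian measures, gives
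\[
g(\zeta')^2\le g(\zeta)\exp\big(\|\zeta-\zeta'\|^2/\eta\big).
\]
Hence $g(Z)\ge\kappa\triangleq(\eta/2)^2e^{-\varrho^2/\eta}$ with probability at least $1-\eta$. Since $\sum_j\pi_j(y)\le3k/\eta^2$, the list $\{j:\pi_j(y^\ell)\ge\kappa\}$ has $O(k)$ elements. Lemma \ref{lem:list} now gives
\begin{equation}\label{eq:HVy}
\sH(V_\ell\,|\,y^\ell)\le(\eta+o(1))kL .
\end{equation}

\emph{Step 3: the entropy power inequality.} Let $W_\ell=(V_1,\dots,V_\ell)$, with $W_0$ constant, and let $I_\ell=I(V_\ell;y^\ell\,|\,W_{\ell-1})$. By \eqref{eq:HVy}, $I_\ell\ge\sH(V_\ell|W_{\ell-1})-(\eta+o(1))kL$. Summing, and using $\sH(W_\ell)\ge\sH(V_\ell)$ and \eqref{eq:HV}, we obtain
\begin{equation}\label{eq:sumI}
I_1+\dots+I_\ell\ge\big(\ell/p-(p+5)\eta-o(1)\big)kL .
\end{equation}
Put $\sN_\ell=\sN(y^\ell|W_{\ell-1})$ for $\ell\le p-1$, and $\sN_p=0$. For $\ell\le p-2$, the pair $(s,y^\ell)$ has the same distribution as $(s,y^{\ell+1}+\sqrt\delta Z')$. So (F4) gives $\sN(y^\ell|W_\ell)\ge\sN_{\ell+1}+\delta$. The same inequality holds for $\ell=p-1$, because $\sN(y^{p-1}|W_{p-1})\ge\sN(y^{p-1}|s)=\delta$. Thus
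\[
\sN_\ell=e^{2I_\ell/n}\,\sN(y^\ell|W_\ell)\ge e^{2I_\ell/n}(\sN_{\ell+1}+\delta).
\]
We iterate this inequality and use $\sN_1\le1+\omega_1^2\le C^2/(C^2-1)$. The result is
\[
C^2\ge\frac1p\sum_{\ell=1}^{p-1}\exp\Big(\frac2n(I_1+\dots+I_\ell)\Big).
\]
Now insert \eqref{eq:sumI}, and let $N\to\infty$, then $\eta\to0$, and then $p\to\infty$. We obtain $C_0^2\ge\int_0^1e^{\rho_1u}du$. This contradicts $\rho_1>\rho_*(C_0)$.

\subsubsection{The case $C\to\infty$}
Take $\gamma_i$ iid $N(0,1)$. For $t\ge0$, write $y(t)=e^ty_{e^{-t}}$ and define
\[
U(t)\triangleq I(s;y(t)),\qquad\Phi(t)\triangleq I(\bar x;y(t)\,|\,s).
\]
These are the information about the positions and about the values of the non-zero entries. Their sum is $I(\bar x;y(t))=\sh(y_{e^{-t}})-\sh(Z)+nt$. Adding independent noise decreases mutual information and increases entropy. Hence $U+\Phi$ is non-decreasing and $U+\Phi-nt$ is non-increasing. So $U+\Phi$ is Lipschitz, and
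\begin{equation}\label{eq:rate}
(U+\Phi)'(t)\le n\quad\text{for almost every }t .
\end{equation}

\emph{Step 1: positions cannot be learned without occupying dimensions.} Let $c_i=e^t\sqrt b\,Ae_{s_i}$, $\Sigma_i=I+\sum_{j\ne i}c_jc_j^T$ and $\lambda_i=c_i^T\Sigma_i^{-1}c_i$. Given $s$, the vector $y(t)$ is $N(0,\Sigma_i+c_ic_i^T)$. Hence $\Phi(t)=\frac12\E\log\det(I+\sum_jc_jc_j^T)$ is smooth, and the Sherman--Morrison formula gives
\[
\Phi'(t)=\sum_{i=1}^k\E\,\frac{\lambda_i}{1+\lambda_i}.
\]
Since the $s_i$ are independent, $U(t)\le\sum_iI(s_i;y(t)\,|\,s_{-i})$, where $s_{-i}=(s_j)_{j\ne i}$. Revealing whether $\lambda_i>\sqrt L$ changes the $i$th term by at most $\log2$. On the event $\lambda_i>\sqrt L$, the conditional information is at most $\log b\le L$. On its complement, the conditional information is at most the average Kullback--Leibler divergence of $N(0,\Sigma_i+c_ic_i^T)$ from $N(0,\Sigma_i)$. This divergence equals $\frac12(\lambda_i-\log(1+\lambda_i))\le\sqrt L/2$. Finally,
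\[
\PP(\lambda_i>\sqrt L)\le(1+L^{-1/2})\,\E\frac{\lambda_i}{1+\lambda_i}.
\]
Adding these bounds, we find that for large $N$ and all $t$,
\begin{equation}\label{eq:key}
U(t)\le L\,\Phi'(t)+2k\sqrt L .
\end{equation}

\emph{Step 2: a differential inequality.} By \eqref{eq:rate} and \eqref{eq:key}, $U'\le n+2k/\sqrt L-U/L$ almost everywhere. The covariance bound gives $U(0)\le\frac n2\log2\le n$. Integrating, we get
\[
U(t)\le n+\big(nL+2k\sqrt L\big)\big(1-e^{-t/L}\big).
\]
At $t=\rho_*/2$ we have $1-e^{-t/L}=k/n_*$. Also, $n\le k(1+2L/\rho_*)=o(kL)$ because $\rho_*\to\infty$. Therefore
\begin{equation}\label{eq:Uupper}
U(\rho_*/2)\le(1-\epsilon+o(1))\,kL .
\end{equation}

\emph{Step 3: the decoder learns more than this.} Test the decoder at $\omega=e^{-\rho_*/2}$. By \eqref{eq:nstar}, $C^2\omega^2\le1/\rho_*\to0$. So Lemma \ref{lem:reduction} gives $\|\hat x-\bar x\|^2=o(k)$ with probability $1-o(1)$. Choose $\kappa\to0$ so slowly that this error is $o(\kappa^2k)$. Let $\Lambda=\{j:|\hat x_j|>\kappa\}$, replaced by the empty set if it has more than $2k$ elements. This replacement occurs with probability $o(1)$. If $|\hat x_{s_i}|\le\kappa$, then either $|\gamma_i|\le2\kappa$ or $|\hat x_{s_i}-\gamma_i|>\kappa$. Hence the expected number of $s_i$ outside $\Lambda$ is $o(k)$. Lemma \ref{lem:list} with $J=[k]$ gives $\sH(s|y_\omega)=o(kL)$, that is, $U(\rho_*/2)\ge(1-o(1))kL$. This contradicts \eqref{eq:Uupper} and completes the proof of Theorem \ref{thm:lower}. \hfill$\Box$

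\section{Conclusion and future work}\label{sec:conclusion}

We have determined, up to a factor $1+o(1)$, the number of non-adaptive measurements needed for reliable $\ell_2/\ell_2$ recovery when $k=o(N)$. The threshold is attained in polynomial time by hard thresholding, once random gains have removed the least favorable signals of its state evolution. The converse shows that no other design, including spatial coupling, improves the leading term.

Several questions remain. Theorem \ref{thm:lower} shows that the failure probability cannot vanish below $n_*$; we have not shown that it tends to one. We have not treated approximation factors that tend to one with $N$, or sparsity proportional to $N$, and we do not know whether condition \eqref{eq:kcond} can be removed when $C$ is unbounded. Our error terms decay only as powers of $\log(N/k)$, so the behavior at moderate dimensions needs a separate study. Finally, our matrix is dense. It would be interesting to know whether $n_*$ can be attained with a sparse matrix or with sublinear decoding time.

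\end{document}
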